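\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\On{{\rm O}}\def\SOn{{\rm SO}}
\def\Spin{{\rm Spin}}\def\sn{{\rm sn}}\def\ev{{\rm ev}}\def\diag{{\rm diag}}
\def\Hom{{\rm Hom}}\def\Sym{{\rm Sym}}\def\re{{\rm Re}\,}
\def\A{{\mathbb A}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}
\def\cS{{\mathcal S}}\def\cP{{\mathcal P}}\def\cM{{\mathcal M}}\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}\def\cN{{\mathcal N}}
\def\g{{\mathfrak g}}\def\h{{\mathfrak h}}\def\p{{\mathfrak p}}
\def\gb{{\mathfrak b}}\def\gu{{\mathfrak u}}
\def\bs{\backslash}\def\tp{{}^t}\def\half{\tfrac12}\def\GG{G^{\square}}

\begin{document}

\title[Spinor Norms and Orthogonal Cycles]{Spinor Norms, Orthogonal Periods and the Cuspidal Cohomology of $\SL_n$}
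\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-global principle for the orthogonal periods of cusp forms on $\GL_n$, twisted by a quadratic character of the spinor norm. We apply it to arithmetic quotients of $\SL_n(\R)$ with $n\ge3$. For $\SL_n(\Z)$, and for $\Gamma_0(N)$ and $\Gamma_1(N)$ with $N$ squarefree, we show that the totally geodesic cycles attached to rational quadratic forms detect all of the cuspidal cohomology in the lowest degree $\lfloor n^2/4\rfloor$. For the same groups, a cusp form whose integrals over the periodic orbits of $\SOn(n_+,n_-)^\circ$ all vanish is a limit of coboundaries. At arbitrary level, the classes missed by the cycles are characterized by a local condition.
\end{abstract}

\maketitle

\section{Introduction}

We have two aims: (1) to prove a local-global principle for orthogonal periods on $\GL_n$ that allows the period to be twisted by the spinor norm, and (2) to deduce that, for $\SL_n(\Z)$ and many of its congruence subgroups, the cuspidal cohomology in the lowest degree is completely detected by totally geodesic cycles attached to quadratic forms.

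\subsection{General theory}

Let $G=\GL_n$ with $n\ge3$, and let $F$ be a number field with adele ring $\A$. Suppose $q\in G(F)$ is symmetric and $\chi$ is an idele class character with $\chi^2=1$. Composing $\chi$ with the spinor norm gives an automorphic character $\chi_q$ of $\On(q)(\A)$. We study the periods
$$\cP_q(\xi)=\int_{\On(q)(F)\bs\On(q)(\A)}\xi(h)\,\chi_q(h)\,dh$$
of the forms $\xi$ in a cuspidal representation $\pi$ of $G(\A)$. Call a local component $\pi_v$ \emph{$\chi_v$-distinguished} if, for some form $q_v$ over $F_v$, it has a nonzero linear form transforming under $\On(q_v)$ by the analogous local character.

Theorem \ref{thm:global} says that some $\cP_q$ is nonzero on $\pi$ exactly when every $\pi_v$ is $\chi_v$-distinguished. More is true. At finitely many places one may prescribe the class of $q$ and the local component of $\xi$, provided only that this component is not annihilated by all of the local linear forms. By varying $\chi$ we obtain a version for spinor kernels, Corollary \ref{cor:spin}.

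The local input is Theorem \ref{thm:local}. It shows, over every local field of characteristic $0$, that integration of matrix coefficients over $\On(q_v)$ detects every vector that is detected by some equivariant linear form. It also reduces distinction to the discrete series. We then show that a discrete series representation $\delta$ of a $p$-adic general linear group is $\chi$-distinguished whenever $\delta\not\cong\delta\otimes\chi$. In particular, when $n$ is odd and $\chi\ne1$, all discrete series representations of $\GL_n$ are $\chi$-distinguished.

\subsection{Orthogonal cycles}

Let $\Gamma$ be a congruence subgroup of $\SL_n(\Z)$ and let $X=\SL_n(\R)/\SOn(n)$. The lowest degree in which $\Gamma$ can have cuspidal cohomology is
$$d=\lfloor n^2/4\rfloor .$$
This is also the dimension of the symmetric space of $\SOn(\lceil n/2\rceil,\lfloor n/2\rfloor)$. Rational quadratic forms of that signature therefore give totally geodesic $d$-cycles in $\Gamma\bs X$, which we call \emph{orthogonal cycles}.

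Suppose $\Gamma$ is $\SL_n(\Z)$, or is $\Gamma_0(N)$ or $\Gamma_1(N)$ with $N$ squarefree. Our main theorem, Theorem \ref{maintheorem}, asserts that \emph{every nonzero class in $H^d_{\rm cusp}(\Gamma,\C)$ has a nonzero integral over some orthogonal cycle}. Equivalently, the cuspidal projections of the dual classes of these cycles span the cuspidal cohomology in the complementary degree. For $n=3$ and $n=4$ the compact cycles suffice. Thus closed totally geodesic surfaces detect all cuspidal classes of degree two for these subgroups of $\SL_3(\Z)$. (Nonzero cuspidal classes exist, for example, for $\Gamma_0(53)\subset\SL_3(\Z)$ \cite{AGG} and for $\SL_{79}(\Z)$ \cite{BCG}.)

The theorem also contains a dynamical statement, valid for every indefinite signature $(n_+,n_-)$. A smooth cusp form on $\Gamma\bs\SL_n(\R)$ has integral zero over every periodic orbit of $\SOn(n_+,n_-)^\circ$ if and only if it is a limit of coboundaries. This is an analogue of the theorem of Liv\v sic \cite{Li}, which S.~Katok \cite{K} applied to the periods of modular forms along closed geodesics.

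At arbitrary level, the cycles detect exactly the classes whose components at the finite places are distinguished by spinor kernels. We do not make this condition explicit in every case, since we do not decide the distinction of $\delta$ when $\delta\cong\delta\otimes\chi$.

Let us place these results in context. Orthogonal periods with $\chi=1$ are the subject of a conjecture of Jacquet \cite{Ja}, which relates them to the metaplectic correspondence. The associated relative trace formula is studied in \cite{Ma} and \cite{Do}. The local problem for $\chi=1$ and odd residue characteristic was solved by Hakim and Lansky \cite{HL} for tame supercuspidal representations with $n$ odd, and by Zou \cite{Zo} for all supercuspidal representations. The case $\chi=1$ of Theorem \ref{thm:global} contains the local-global principle suggested by Jacquet's conjecture, but it does not suffice for our purposes. When $n$ is odd, the untwisted periods vanish identically on every representation that contributes to $H^d_{\rm cusp}(\Gamma,\C)$. (See \S\ref{sec:main}.)

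Cohomology classes have long been constructed from totally geodesic cycles; see \cite{MR}, \cite{AB} and, for $\SL_3(\Z)$, \cite{LS}. For several other subgroups of $\GL_n$ the cuspidal periods all vanish \cite{AGR}. The closest spanning theorems that we know are those of Bergeron, Millson and M{\oe}glin \cite{BMM}, which concern orthogonal groups in small degree and rest on the theta correspondence.

Our global argument adapts the method of Matringe, Offen and Yang \cite{MOY}, itself inspired by \cite{JLR}, in which one doubles the rank and compares the contributions of an open and a closed orbit. In our setting the roles of these orbits are exchanged and there are infinitely many open orbits over $F$. As in \cite{LR}, we work with pseudo-Eisenstein series. The local integrals are those of \cite{SV}. For $p$-adic fields and trivial characters, their convergence is studied in \cite{GO} and their behavior on the discrete series in \cite{Zh}. The archimedean nonvanishing rests on a positivity theorem of Sun \cite{Su2}.

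\section{Notation and Background}\label{sec:background}

The field $F$ is always a local field of characteristic $0$ or a number field. We put $G=\GL_n$ and $x^*=\tp x^{-1}$. Over a local field, we do not distinguish between a group and its $F$-points. Let $\cS$ be the set of symmetric matrices in $G$, and for $q\in\cS$ let $\On(q)=\{h:\tp hqh=q\}$. We write $q\cong q'$ if $q'=\tp gqg$ for some $g\in G$.

The spinor norm $\sn:\On(q)\to F^\times/(F^\times)^2$ sends the reflection in $x$ to $\tp xqx$. It is compatible with isometries and orthogonal sums, and it is trivial on unipotent elements. The \emph{spinor kernel} $\Omega(q)$ is its kernel in $\SOn(q)$, which is the image of $\Spin(q)(F)$. For a character $\chi$ with $\chi^2=1$, let $\chi_q=\chi\circ\sn$. If $y\in\On(q)$ then $y^*=qyq^{-1}$ lies in $\On(q^{-1})$, and
\begin{equation}\label{eq:sn}
\chi_{-q^{-1}}(y^*)=\chi(\det y)\,\chi_q(y).
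\end{equation}

By Witt's theorem, the orbit of a subspace $W$ of a nondegenerate quadratic space $V$ is determined by the isometry class of $W$. Suppose that $W$ has a nonzero radical $R$. Write
\begin{equation}\label{eq:witt}
V=R\oplus W_1\oplus W_2\oplus R',\qquad W=R\oplus W_1,
\end{equation}
where $R'$ is isotropic and dual to $R$, and where $W_1$, $W_2$ and $R\oplus R'$ are mutually orthogonal. Let $U_R$ be the unipotent radical of the stabilizer of $R$ in $\On(V)$. The stabilizer of $W$ is $(\GL(R)\times\On(W_1)\times\On(W_2))\ltimes U_R$. The image of $U_R$ in $\GL(W)\times\GL(V/W)$ is
\begin{equation}\label{eq:image}
\Hom(W_1,R)\times\Hom(R',W_2),
\end{equation}
which is the unipotent radical of a parabolic subgroup.

Now let $F$ be local. Representations are smooth and of finite length. If $F$ is archimedean, they are Casselman--Wallach representations, linear forms are continuous and tensor products are completed. We use $\times$ for normalized parabolic induction. With $\chi$ understood, $\pi[q]$ denotes the largest (Hausdorff) quotient of $\pi$ on which $\On(q)$ acts by $\chi_q$. So $\pi$ is $\chi$-distinguished when $\pi[q]\neq0$ for some $q$.

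We call $\pi$ \emph{nearly tempered} if
\begin{equation}\label{eq:nt}
\pi=\delta_1|\det|^{e_1}\times\cdots\times\delta_k|\det|^{e_k},
\end{equation}
where the $\delta_i$ are unitary discrete series representations and the $e_i$ are real with $e:=\max|e_i|<\half$. The local components of unitary cuspidal representations are nearly tempered \cite{JS}.

Let $K$ be the standard maximal compact subgroup of $G$ and let $\Xi$ be Harish-Chandra's function. For $g\in K\diag(t_1,\dots,t_n)K$, put $\nu(g)=\prod\max(|t_i|,|t_i|^{-1})$. Recall from \cite{Wp} and \cite{Wa} that
\begin{equation}\label{eq:xi}
\int_K\Xi(xky)\,dk=\Xi(x)\,\Xi(y),
\end{equation}
and that $\Xi(g)\ll\prod_{i<j}|t_i/t_j|^{1/2}(1+\log\nu(g))^{C}$ when $|t_1|\le\dots\le|t_n|$. Smooth matrix coefficients of tempered representations are bounded by multiples of $\Xi$ (see \cite{Wp}, \cite{Su1}). Inserting this bound in the integral over $K$ that defines a matrix coefficient of (\ref{eq:nt}) gives
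\begin{equation}\label{eq:bound}
|\langle\pi(g)\xi,\xi'\rangle|\le p(\xi)\,p'(\xi')\,\Xi(g)\,\nu(g)^e,
\end{equation}
with continuous seminorms $p$ and $p'$. The same holds for tensor products of nearly tempered representations.

\section{Distinguished representations: local theory}

Throughout this section, $F$ is local, $n\ge1$, and $\chi$ is fixed.

\subsection{Integrals of matrix coefficients}

For $\xi\in\pi$ and $\xi'\in\pi^\vee$, define
$$\alpha_q(\xi,\xi')=\int_{\On(q)}\langle\pi(h)\xi,\xi'\rangle\,\chi_q(h)\,dh .$$
If $\pi$ is unitary, we identify $\pi^\vee$ with the conjugate representation $\bar\pi$.

\begin{lemma}\label{lem:conv}
If $e<\half$ then $\Xi\nu^e$ is integrable over $\On(q)$. Hence, for nearly tempered $\pi$, the integral $\alpha_q$ converges absolutely and defines a pairing of $\pi[q]$ with $\pi^\vee[q]$.
\end{lemma}

\begin{proof}
Let $r$ be the Witt index of $q$. The Cartan decomposition of $\On(q)$ involves the elements $\diag(t_1,\dots,t_r,1,\dots,1,t_r^{-1},\dots,t_1^{-1})$ with $|t_1|\ge\dots\ge|t_r|\ge1$, and the Haar measure has density $O(\prod|t_i|^{n-2i})$. On these elements $\Xi\nu^e$ is bounded, up to logarithms, by $\prod|t_i|^{2e-(n+1-2i)}$. The product $\prod|t_i|^{2e-1}$ is integrable.
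\end{proof}

\subsection{Open orbits}

Let $\pi_1$ and $\pi_2$ be nearly tempered representations of $\GL_{n_1}$ and $\GL_{n_2}$, where $n_1+n_2=n$. For real $s$, we view
$$\Pi=\pi_1|\det|^s\times\pi_2|\det|^{-s}$$
as the space of smooth sections of a bundle on the Grassmannian of $n_1$-dimensional subspaces of $F^n$. Let $\Pi^\circ$ consist of the sections with compact support in the set of subspaces that are nondegenerate for $q$. This set is a finite union of open orbits, with stabilizers of the form $\On(q_1)\times\On(q_2)$. Frobenius reciprocity gives
\begin{equation}\label{eq:open}
\Pi^\circ[q]\cong\bigoplus(\pi_1\otimes\pi_2)[q_1\oplus q_2].
\end{equation}
The sum is over the classes of pairs with $q_1\oplus q_2\cong q$, the coinvariants on the right are taken under $\On(q_1)\times\On(q_2)$, and the map is integration over the orbits against $\chi_q$.

\begin{proposition}\label{prop:open}
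If $s\ge0$, a linear form on $\Pi$ that transforms under $\On(q)$ by $\chi_q$ and vanishes on $\Pi^\circ$ is zero.
\end{proposition}

\begin{proof}
Suppose not. Then the orbit of some degenerate subspace $W$ is open in the support of the form. Use the notation of (\ref{eq:witt}), let $r=\dim R\ge1$, and let $z(t)$ act by $t,1,1,t^{-1}$ on the four summands. When $F$ is archimedean we take $t>0$.

Bruhat's theory \cite[Chapter 5]{War}, or Frobenius reciprocity when $F$ is nonarchimedean, yields a nonzero linear form on the tensor product of the fiber at $W$ with a symmetric power of the complexified conormal space of the orbit. (The power is $0$ in the nonarchimedean case.) This form transforms under the stabilizer of $W$ by $\chi_q$ times the modulus character. The conormal space is $\Sym^2R$. So $U_R$ acts trivially on the symmetric power, and $z(t)$ acts on it by $|t|^\kappa$ for some $\kappa\ge0$.

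Put $\rho=\pi_1\otimes\pi_2$. On the fiber, $z(t)$ acts by $|t|^{2rs+rn/2}\rho(z(t))$. The modulus character of the stabilizer takes the value $|t|^{r(n-r-1)}$ at $z(t)$. We therefore obtain a nonzero linear form $\lambda$ on $\rho$ that is invariant under the group $U'$ in (\ref{eq:image}) and satisfies $\lambda\circ\rho(z(t))=c(t)\lambda$, where
$$|c(t)|=|t|^{rn/2-r^2-r-2rs-\kappa}.$$

Let $L$ be the centralizer of $z$ in $\GL_{n_1}\times\GL_{n_2}$ and let $\bar U'$ be opposite to $U'$. Choose $\xi$ with $\lambda(\xi)\ne0$. Let $\psi\ge0$ be a nonzero test function supported in a small neighborhood of $1$ in $U'L\bar U'$. Then $\xi'=\int\psi(g)\,\lambda\circ\rho(g)\,dg$ lies in $\rho^\vee$. Writing $g=ul\bar u$, we have
$$\langle\rho(z(t))\xi,\xi'\rangle=c(t)\int\psi(g)\,\lambda\big(\rho(l\,z(t)^{-1}\bar u\,z(t))\xi\big)\,dg .$$
As $t\to0$ we have $z(t)^{-1}\bar uz(t)\to1$, so the integral tends to a nonzero limit. The matrix coefficient is thus $\gg|t|^{rn/2-r^2-r}$ for small $t$. But (\ref{eq:bound}) bounds it, up to logarithms, by $|t|^{rn/2-r^2-2re}$ with $2e<1$. This is a contradiction.
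\end{proof}

\subsection{Nondegeneracy of $\alpha_q$}

\begin{lemma}\label{lem:ds}
If $\delta$ is a unitary discrete series representation, then $\alpha_q$ is a nondegenerate pairing of $\delta[q]$ with $\delta^\vee[q]$. These spaces have finite dimension if $F$ is archimedean.
\end{lemma}

\begin{proof}
The claim is clear if $\On(q)$ is compact. In the archimedean case, this leaves only $\GL_2(\R)$ and $\On(1,1)$. Twist $\delta$ so that the positive scalars act trivially, and let $A=\{\diag(t,t^{-1}):t>0\}$, a normal subgroup of finite index in $\On(1,1)$. In the Kirillov model put $Z_\pm(\xi)=\int_{\pm x>0}\xi(x)\,d^\times x$. Then $\int_A\langle\delta(a)\xi,\xi'\rangle\,da$ is a positive multiple of $\sum_\pm Z_\pm(\xi)\overline{Z_\pm(\xi')}$. For each character of the group $\diag(\R^\times,1)$, the space of equivariant forms on $\delta$ has dimension at most one \cite{SZ}. So $Z_+$ and $Z_-$ form a basis of the $A$-invariant forms. The claim follows on decomposing under the finite group $\On(1,1)/A$.

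Now let $F$ be nonarchimedean. Let $\ell$ be a linear form on $\delta[q]$, and fix a unit vector $\eta\in\delta$. We first show that
\begin{equation}\label{eq:reltemp}
|\ell(\delta(g)\eta)|\ll\Xi_q(g):=\int_{\On(q)}\Xi(hg)\,dh .
\end{equation}
By the polar decomposition \cite[Theorem 1.1]{BO}, $G$ is a finite union of sets $\On(q)TC$, where $C$ is compact and $T$ is the diagonal torus for some orthogonal basis. Let $B$ be a Borel subgroup containing $T$. Take a small congruence subgroup $B_0$ of $B$ that fixes the finitely many vectors $\eta'\in\delta(C)\eta$. The Lie algebras of $\On(q)$ and $B$ are complementary, so $(\ker\chi_q)B_0$ contains a compact open subgroup $K'$ of $G$. If $t\in T$ and $t^{-1}B_0t\subset B_0$, then $\ell(\delta(kt)\eta')=\ell(\delta(t)\eta')$ for all $k\in K'$. So $\ell(\delta(t)\eta')$ is a smooth matrix coefficient on this cone, and it is $O(\Xi(t))$. As $B$ varies these cones cover $T$. Since $\Xi_q(tc)\gg\Xi(t)$ for $c\in C$, we get (\ref{eq:reltemp}).

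By (\ref{eq:xi}), the average of $\Xi_q(kg)$ over $k\in K$ is $\Xi_q(1)\Xi(g)$. Matrix coefficients of $\delta$ lie in the Harish-Chandra Schwartz space modulo the center $Z$. Hence, for $\xi\in\delta$, the integral
$$\int_{Z\bs G}\langle\xi,\delta(g)\eta\rangle\,\ell(\delta(g)\eta)\,dg$$
converges absolutely. It is unchanged if $\ell$ is replaced by its average over a compact open subgroup fixing $\xi$. By Schur orthogonality, it is therefore a fixed nonzero multiple of $\ell(\xi)$. On the other hand, integrating first over $\On(q)$ gives a constant multiple of
$$\int_{Z\On(q)\bs G}\alpha_q(\xi,\delta(g)\eta)\,\ell(\delta(g)\eta)\,dg .$$
So $\alpha_q(\xi,\cdot)=0$ implies $\ell(\xi)=0$. The same argument applies to $\delta^\vee$.
\end{proof}

\begin{theorem}\label{thm:local}
If $\pi$ is nearly tempered, then $\alpha_q$ is a nondegenerate pairing of $\pi[q]$ with $\pi^\vee[q]$. With the notation of (\ref{eq:nt}),
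$$\pi[q]\cong\bigoplus\delta_1[q_1]\otimes\cdots\otimes\delta_k[q_k],$$
the sum being over the classes of tuples with $q_1\oplus\cdots\oplus q_k\cong q$. In particular, $\pi$ is $\chi$-distinguished if and only if every $\delta_i$ is.
\end{theorem}

\begin{proof}
We use induction on $k$, proving also that $\pi[q]$ has finite dimension if $F$ is archimedean. Since $|\det|$ is trivial on $\On(q)$, the case $k=1$ is Lemma \ref{lem:ds}. Let $\pi=\pi_1\times\pi_2$. By (\ref{eq:open}), we have $\pi^\circ[q]=\bigoplus\pi_1[q_1]\otimes\pi_2[q_2]$. The map $\pi^\circ[q]\to\pi[q]$ has dense image by Proposition \ref{prop:open}, and so it is surjective. The same is true for $\pi^\vee$.

The pairing of $f\in\pi^\circ$ with $f'\in(\pi^\vee)^\circ$ is a sum of integrals over the open orbits. Regard the restrictions of $f$ and $f'$ to an orbit with stabilizer $H'=\On(q_1)\times\On(q_2)$ as functions on $\On(q)$. This orbit contributes to $\alpha_q(f,f')$ a positive multiple of
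\begin{multline*}
\int_{H'\bs\On(q)}\int_{\On(q)}\langle f(h),f'(h')\rangle\,\chi_q(hh')\,dh\,dh'\\
=\int_{H'\bs\On(q)}\int_{H'\bs\On(q)}(\alpha_{q_1}\otimes\alpha_{q_2})(f(h),f'(h'))\,\chi_q(hh')\,dh\,dh'.
\end{multline*}
These integrals converge absolutely by Lemma \ref{lem:conv}. Thus $\alpha_q$ pulls back to a direct sum of positive multiples of the pairings $\alpha_{q_1}\otimes\alpha_{q_2}$, which is nondegenerate by induction. It follows that both surjections are bijections and that $\alpha_q$ is nondegenerate.
\end{proof}

\subsection{The doubled space}\label{sec:double}

The following matrices will be used over both local and global fields:
$$w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad m(a)=\begin{pmatrix}a&0\\0&a^*\end{pmatrix}.$$
They lie in $\GG=\GL_{2n}$. Let $P=MU$ be the standard parabolic subgroup of type $(n,n)$ and let $H=\On(w)$. Then $P_H=P\cap H$ has Levi factor $M_H=m(G)$, and its unipotent radical $U_H$ consists of the $u(x)$ with $x$ antisymmetric. At $m(a)$, its modulus character is $|\det a|^{n-1}$ and $\chi_w$ is $\chi(\det a)$.

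For $q\in\cS$, put
$$\gamma_q=u(q^{-1})\,w\,u(-q/2)=\begin{pmatrix}q^{-1}&1/2\\1&-q/2\end{pmatrix}.$$
Direct multiplication shows that
\begin{equation}\label{eq:gamma}
\tp\gamma_q\,\diag(q,-q^{-1})\,\gamma_q=w,\qquad \gamma_{\tp gqg}=m(g^{-1})\,\gamma_q\,m(g^*).
\end{equation}
So the double cosets $P\gamma_qH$ correspond to the orbits of nondegenerate subspaces, and they are indexed by the classes of $q$. The group $H_q=H\cap\gamma_q^{-1}P\gamma_q$ consists of the elements
$$\iota(x,y)=\gamma_q^{-1}\diag(x,y^*)\gamma_q,\qquad x,y\in\On(q).$$
By (\ref{eq:sn}) and (\ref{eq:gamma}),
\begin{equation}\label{eq:iota}
\chi_w(\iota(x,y))=\chi_q(x)\chi_q(y)\chi(\det y),\qquad\iota(x,x)=m(x^*).
\end{equation}

Let $\pi$ be irreducible, unitary and nearly tempered. Define $\pi'$ on the space of $\bar\pi$ by $\pi'(b)=\chi(\det b)\bar\pi(b^*)$, and let
$$I(s)=\pi|\det|^s\times\pi'|\det|^{-s},\qquad I'(s)=\pi'|\det|^s\times\pi|\det|^{-s}.$$
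We realize both on functions with values in $\pi\otimes\bar\pi$. The standard intertwining operator $\cM(s):I(s)\to I'(-s)$ is then $\cM(s)f(g)=\int_Uf(wug)\,du$. Let $\beta$ be the linear form on $\pi\otimes\bar\pi$ given by the inner product. If $f$ lies in $I(-\half)$ or $I'(-\half)$, then $\beta(f(m(a)h))=|\det a|^{n-1}\chi(\det a)\beta(f(h))$. Hence
$$J(f)=\int_{P_H\bs H}\beta(f(h))\,\chi_w(h)\,dh$$
is a linear form on each of these spaces that transforms under $H$ by $\chi_w$. It is nonzero, because every smooth section on the closed orbit $P_H\bs H$ extends to $P\bs\GG$.

\begin{corollary}\label{cor:suff}
A character $\omega$ of $F^\times$ has $\omega[q]\neq0$ if and only if $\omega(-1)=\chi(q)$. If $F$ is nonarchimedean and $\delta$ is a unitary discrete series representation with $\delta\not\cong\delta\otimes\chi$, then $\delta$ is $\chi$-distinguished.
\end{corollary}

\begin{proof}
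The first claim holds because $\sn(-1)=q$ in dimension one. For the second, take $\pi=\delta$. Then $\pi'\cong\delta\otimes\chi$ by the theorem of Gelfand and Kazhdan. The segments of $\delta|\det|^{1/2}$ and $\pi'|\det|^{-1/2}$ lie on different cuspidal lines. So $I'(-\half)$ is irreducible and isomorphic to $I(\half)$ \cite[Theorem 9.7]{Ze}. Thus $J$ gives a nonzero equivariant form on $I(\half)$. By Proposition \ref{prop:open} and (\ref{eq:open}), some $\delta[q]$ is nonzero.
\end{proof}

We next relate $J$ to $\alpha_q$. Fix $\psi\in C_c^\infty(H)$ with integral $1$. Given $q$ and $\xi,\xi'\in\pi$, define $f\in I(\half)$, supported in $P\gamma_qH$, by
\begin{equation}\label{eq:section}
f(\gamma_qh)=\chi_w(h)\int_{\On(q)^2}\psi(\iota(x,y)h)\,\chi_q(xy)\;\pi(x)^{-1}\xi\otimes\overline{\pi(y)^{-1}\xi'}\;dx\,dy .
\end{equation}
This has the required equivariance under $H_q$, by (\ref{eq:iota}).

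\begin{proposition}\label{prop:identity}
For this $f$, we have $J(\cM(\half)f)=c\,\alpha_q(\xi,\xi')$ with $c>0$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:A1} allows us to write $J(\cM(\half)f)$ as an absolutely convergent integral over $P_H\bs H$ and $U$. Decompose $U$ as the product of $U_H$ and the group of $u(z)$ with $z$ symmetric. We get
$$J(\cM(\half)f)=\int_{M_H\bs H}\int\beta\big(f(w\,u(z)h)\big)\,\chi_w(h)\,dz\,dh .$$
For invertible $z$ we have $wu(z)\in U\gamma_{-2z}$, so only the $z$ with $-2z\cong q$ contribute. These form a single $M_H$-orbit, and the stabilizer of $-q/2$ is $\Delta=\{\iota(x,x)\}$. Up to positive constants, the integral therefore equals
$$\int_{\Delta\bs H}\beta(f(\gamma_qh))\,\chi_w(h)\,dh=\int_{H_q\bs H}\alpha_q(f(\gamma_qh))\,\chi_w(h)\,dh,$$
where $\alpha_q$ is viewed as a linear form on $\pi\otimes\bar\pi$. By (\ref{eq:section}), this is $\alpha_q(\xi,\xi')\int_H\psi$.
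\end{proof}

\section{Twisted orthogonal periods}

Now let $F$ be a number field and $n\ge3$. We write $[L]=L(F)\bs L(\A)$ for an $F$-group $L$, and $A_\infty$ for the positive real scalars. Fix $\chi$, and fix an irreducible space $\pi$ of smooth cusp forms on $A_\infty\bs[G]$. The periods $\cP_q$ converge, since cusp forms are bounded and $[\On(q)]$ has finite volume.

Here is the plan. We integrate a pseudo-Eisenstein series on $\GG$ over $[H]$. The open orbits contribute products of two periods $\cP_q$, and the closed orbit contributes $J$. The functional equation lets us write the same series in a second way, in which the open orbits are negligible and the closed orbit contributes $J\circ\cM(\half)$. Proposition \ref{prop:identity} shows that the latter term can be made nonzero.

\subsection{Pseudo-Eisenstein series}

We use the adelic versions of the objects in \S\ref{sec:double}, with $\beta$ the Petersson product. Let $\ev(\xi\otimes\bar\xi')=\xi(1)\overline{\xi'(1)}$. For an Iwasawa decomposition $g=umk$ with $m=\diag(a,b)$, put
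$$|g|=|\det a/\det b|,\qquad\|g\|_P=\max(|g|,|g|^{-1})\,\|m\|_0 .$$
Here $\|m\|_0$ is the infimum of a fixed adelic height on the coset $M(F)A_\infty^2m$. If $f$ lies in $I(0)$ or $I'(0)$, then $f_s(g)=f(g)|g|^s$ lies in $I(s)$ or $I'(s)$.

A \emph{test family} is an entire function $\Phi$, with values in the vectors of $I(0)$ or $I'(0)$ of some fixed level, that decreases rapidly in vertical strips. To it we attach
$$\varphi(g)=\frac1{2\pi i}\int_{\re s=c}\ev\big(\Phi(s)_s(g)\big)\,ds,\qquad\theta_\varphi(g)=\sum_{\gamma\in P(F)\bs\GG(F)}\varphi(\gamma g).$$
The line of integration is arbitrary and cusp forms decrease rapidly, so $\varphi(g)\ll\|g\|_P^{-N}$ for every $N$. By Lemma \ref{lem:A3}, $\theta_\varphi$ is continuous and $\theta_{|\varphi|}$ is bounded.

\begin{lemma}\label{lem:fe}
Let $\Phi$ and $\Phi'$ be test families in $I(0)$ and $I'(0)$ such that $\cM(s)\Phi(s)_s=\Phi'(-s)_{-s}$. Then $\theta_\varphi=\theta_{\varphi'}$.
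\end{lemma}

\begin{proof}
By cuspidality, the constant term of $\theta_\varphi$ along $P$ is $\varphi(g)+\int_{U(\A)}\varphi(wug)\,du$ \cite[II.1.7]{MW}. Taking $c$ large, we see that this is $\varphi+\varphi'$. The operator $I'(-s)\to I(s)$ is the inverse of $\cM(s)$ \cite[IV.1.10]{MW}, so the hypothesis is symmetric in $\Phi$ and $\Phi'$. Hence $\theta_{\varphi'}$ has the same constant term. The bounded function $\theta_\varphi-\theta_{\varphi'}$ is then orthogonal on $A_\infty\bs[\GG]$ to both $\theta_\varphi$ and $\theta_{\varphi'}$, as one sees by unfolding. So it is zero.
\end{proof}

\subsection{Unfolding}

Summing over the classes of $q\in\cS(F)$, define
$$\cO(\varphi)=\sum_q\int_{H_q(F)\bs H(\A)}\varphi(\gamma_qh)\,\chi_w(h)\,dh .$$

\begin{lemma}\label{lem:unfold}
There is a constant $c_0>0$ such that, for every test family,
$$\int_{[H]}\theta_\varphi(h)\,\chi_w(h)\,dh=\cO(\varphi)+c_0\,J\big(\Phi(-\half)_{-1/2}\big).$$
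\end{lemma}

\begin{proof}
Since $\theta_{|\varphi|}$ is bounded and $[H]$ has finite volume, we may unfold the integral over the $H(F)$-orbits of $n$-dimensional subspaces $W\subset F^{2n}$. The nondegenerate subspaces give $\cO(\varphi)$.

Suppose the radical $R$ of $W$ satisfies $0<\dim R<n$. Then (\ref{eq:image}) is the unipotent radical of a proper parabolic subgroup of the Levi quotient $\GL(W)\times\GL(V/W)$. The inner integral over $[U_R]$ vanishes by cuspidality.

The totally isotropic subspaces form one orbit, which gives
$$\int_{P_H(\A)\bs H(\A)}\int_{[G]}\varphi(m(a)h)\,\chi(\det a)\,|\det a|^{1-n}\,da\;\chi_w(h)\,dh .$$
The integral over the elements with $|\det a|=1$ replaces $\ev$ by $\beta$. In the remaining integral over $A_\infty$, the term $\Phi(s)$ appears with the factor $|\det a|^{2s+1}$. Mellin inversion evaluates it at $s=-\half$.
\end{proof}

\begin{lemma}\label{lem:height}
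We have $|\gamma_qh|\le1$ for all $q\in\cS(F)$ and $h\in H(\A)$.
\end{lemma}

\begin{proof}
Let $g=\gamma_qh$ and $x=g^{-1}(e_1\wedge\cdots\wedge e_n)$. As $|\det g|=1$, the standard adelic norm of $x$ is $|g|^{-1/2}$. The quadratic form induced by $w$ on $\bigwedge^nF^{2n}$ takes the value $\det q\in F^\times$ at $x$. At each place, its absolute value is at most the square of the local norm of $x$. The product formula gives $1\le|g|^{-1}$.
\end{proof}

Let $S$ be a finite set of places that contains the archimedean places, the places above $2$, and the places where $\pi$ or $\chi$ is ramified. Let $f=\bigotimes f_v\in I(0)$, where $f_v$ is the normalized spherical vector for $v\notin S$.

\begin{proposition}\label{prop:asymp}
There are a scalar entire function $A(s)$, rapidly decreasing in vertical strips, and a constant $c\ne0$ with the following property. If $\varphi_Y$ is attached to the test family $Y^sA(s)f$, then as $Y\to\infty$,
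$$\cO(\varphi_Y)=c\,Y^{1/2}\prod_{v\in S}J_v\big(\cM_v(\half)f_{v,1/2}\big)+O(Y^{-1/2}).$$
\end{proposition}

\begin{proof}
Let $\Lambda(s)=L^S(s,\pi\times\pi'^\vee)$. By the formula of Gindikin and Karpelevich,
$$\cM(s)f_s=\frac{\Lambda(2s)}{\Lambda(2s+1)}\,\bigotimes_{v\in S}\cM_v(s)f_{v,s}\otimes\bigotimes_{v\notin S}f'_{v,-s},$$
where $f'_v$ is the normalized spherical vector of $I'_v(0)$. The function $\Lambda$ is holomorphic apart from possible simple poles at $0$ and $1$ \cite{JS}, \cite{MW2}. It grows at most exponentially in vertical strips \cite{GS}, and it does not vanish at $1$ \cite{Sh}. Let $j\in\{0,1\}$ be the order of its pole at $1$. With $b_v$ as in Lemma \ref{lem:A2}, put
$$A(s)=e^{s^2}\,s\,(s+\half)\,(s-\half)^j\,\Lambda(2s+1)\prod_{v\in S}b_v(s).$$
Then $\Phi(s)=A(s)f$ is a test family, and $\Phi'(-s)_{-s}=\cM(s)\Phi(s)_s$ defines a test family $\Phi'$. The scalar $A(s)\Lambda(2s)/\Lambda(2s+1)$ is finite and nonzero at $s=\half$. For $v\notin S$, the Iwasawa decomposition of $H(F_v)$ gives $J_v(f'_{v,-1/2})=1$. Hence $J(\Phi'(-\half)_{-1/2})$ is a nonzero constant times the product in the statement.

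Let $\varphi'_Y$ be attached to $Y^{-s}\Phi'(s)$. Lemma \ref{lem:fe} applies to the pair $Y^s\Phi(s)$, $Y^{-s}\Phi'(s)$. So Lemma \ref{lem:unfold} gives
$$\cO(\varphi_Y)+c_0Y^{-1/2}J\big(\Phi(-\half)_{-1/2}\big)=\cO(\varphi'_Y)+c_0Y^{1/2}J\big(\Phi'(-\half)_{-1/2}\big).$$
It remains to bound $\cO(\varphi'_Y)$. Moving the contour to $\re s=N$, we find that $\varphi'_Y(g)\ll Y^{-N}\|g\|_P^{-N}$ on the set $|g|\le1$. By Lemma \ref{lem:height}, only this set contributes. For large $N$, Lemma \ref{lem:A3} now gives $\cO(\varphi'_Y)\ll Y^{-N}$.
\end{proof}

\subsection{The local-global principle}

\begin{theorem}\label{thm:global}
Some $\cP_q$ is nonzero on $\pi$ if and only if every $\pi_v$ is $\chi_v$-distinguished. Assume this holds, and let $S$ be a finite set of places. For $v\in S$, let $q_v\in\cS(F_v)$ and let $\xi_v\in\pi_v$ have nonzero image in $\pi_v[q_v]$. Then there exist $q\in\cS(F)$, elements $g_v\in G(F_v)$ with $\tp g_vqg_v=q_v$, and a vector $\xi^S\in\bigotimes_{v\notin S}\pi_v$ such that
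$$\cP_q\Big(\bigotimes_{v\in S}\pi_v(g_v)\xi_v\otimes\xi^S\Big)\ne0 .$$
\end{theorem}

\begin{proof}
Local distinction is clearly necessary. Assume it holds. We may then enlarge $S$, choosing $q_v$ and $\xi_v$ at the new places, so that Proposition \ref{prop:asymp} applies. For $v\in S$, Theorem \ref{thm:local} provides $\xi'_v$ with $\alpha_{q_v}(\xi_v,\xi'_v)\ne0$. Let $f_{v,1/2}$ be the corresponding section (\ref{eq:section}). By Propositions \ref{prop:identity} and \ref{prop:asymp}, $\cO(\varphi_Y)\ne0$ for large $Y$.

So, for some $q$ and some $h\in H(\A)$, the integral of $\varphi_Y(\gamma_qh'h)\chi_w(h')$ over $h'\in[H_q]$ is nonzero. Note that $\varphi_Y(g)$ is the product of $\ev(f(g))$ and a function of $|g|$, and that $|\gamma_qh'h|$ does not depend on $h'$. In view of (\ref{eq:iota}), we conclude that
$$(\cP_q\otimes\overline{\cP}_q)\big(f(\gamma_qh)\big)\ne0 .$$

Let $v\in S$. Since $f_v$ is supported in $P\gamma_{q_v}H$, we have $q_v=\tp g_vqg_v$ for some $g_v$. Then $\gamma_q=m(g_v)\gamma_{q_v}m(\tp g_v)$ by (\ref{eq:gamma}). So (\ref{eq:section}) expresses $f_v(\gamma_qh_v)$ as an integral, over a compact set of $x,y\in\On(q_v)$, of multiples of
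$$\pi_v(g_vx)\xi_v\otimes\overline{\pi_v(g_vy)\xi'_v}.$$
The element $g_vxg_v^{-1}$ lies in $\On(q)(F_v)$, and hence it changes $\cP_q$ only by a sign. The theorem follows.
\end{proof}

\begin{corollary}\label{cor:spin}
Let $S$ be a finite set of places containing the archimedean places and the places where $\pi$ is ramified. For $v\in S$, let $q_v\in\cS(F_v)$, and suppose that some $\Omega(q_v)$-invariant linear form is nonzero on $\xi_v\in\pi_v$. Then there exist $q$, $g_v$ and $\xi^S$ as above, and an automorphic character $\varepsilon$ of $\On(q)(\A)$ with $\varepsilon^2=1$, such that $\xi=\bigotimes_{v\in S}\pi_v(g_v)\xi_v\otimes\xi^S$ satisfies
$$\int_{[\On(q)]}\xi(h)\,\varepsilon(h)\,dh\ne0 .$$
\end{corollary}

\begin{proof}
The map $(\det,\sn)$ embeds $\On(q_v)/\Omega(q_v)$ in $\{\pm1\}\times F_v^\times/(F_v^\times)^2$. So we may assume that the given linear form transforms by $\det^{i_v}\cdot(\chi_v\circ\sn)$, where $\chi_v^2=1$. The finite group $\prod_{v\in S}\{\pm1\}$ embeds in $A_\infty F^\times\bs\A^\times$. Hence the latter group has a character $\mu$ with $\mu_v(-1)=(-1)^{i_v}$ for $v\in S$. By weak approximation, there is a global $\chi$ with $\chi^2=1$ that has the given components on $S$ and is nontrivial at the finitely many other places where $\mu_v(-1)=-1$.

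For $v\notin S$, the representation $\pi_v\otimes\mu_v$ is induced from characters whose common value at $-1$ is $\mu_v(-1)$. It is $\chi_v$-distinguished, by Theorem \ref{thm:local} and Corollary \ref{cor:suff}. Now apply Theorem \ref{thm:global} to $\pi\otimes\mu$, and take $\varepsilon=(\mu\circ\det)\chi_q$.
\end{proof}

\section{Orthogonal cycles}

From here on, $F=\Q$ and $n\ge3$. Let $K_f$ be an open subgroup of $\GL_n(\widehat\Z)$ with $\det K_f=\widehat\Z^\times$, and let $\Gamma=\SL_n(\Z)\cap K_f$. The groups $\Gamma(N)$, $\Gamma_0(N)$ and $\Gamma_1(N)$ all arise in this way. We have
$$\Gamma\bs\SL_n(\R)=A_\infty G(\Q)\bs G(\A)/K_f .$$
Let $\cC$ be the Fr\'echet space of smooth vectors in the cuspidal part of $L^2(\Gamma\bs\SL_n(\R))$. The supremum norm is continuous on $\cC$. Each $\phi\in\cC$ is a convergent sum of its components $\phi_\pi\in\pi_\infty\otimes\pi_f^{K_f}$.

Call $\pi$ \emph{spinorial} if, for every prime $p$, there is a form $q_p$ such that $\pi_p$ has a nonzero $\Omega(q_p)$-invariant linear form. We say that $\Gamma$ has \emph{Iwahori level} if, for some squarefree $N$, the group $K_f$ contains all the elements that are upper triangular and unipotent modulo $N$. This includes $\SL_n(\Z)$, as well as $\Gamma_0(N)$ and $\Gamma_1(N)$ for squarefree $N$.

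\begin{lemma}\label{lem:iwahori}
If $\Gamma$ has Iwahori level, every $\pi$ with $\pi_f^{K_f}\ne0$ is spinorial.
\end{lemma}

\begin{proof}
Each $\pi_p$ has a nonzero vector fixed by a pro-$p$ Iwahori subgroup, so it is a subquotient of a principal series \cite{MP}. The factors $\delta_i$ in (\ref{eq:nt}) are therefore twists of Steinberg representations. If $\chi_p$ is any nontrivial quadratic character, then $\delta_i\not\cong\delta_i\otimes\chi_p$. Apply Corollary \ref{cor:suff} and Theorem \ref{thm:local}.
\end{proof}

\subsection{Periodic orbits}

Let $q_\infty=\diag(1_{n_+},-1_{n_-})$, with $n_\pm\ge1$ and $n_++n_-=n$. Then $H_0=\Omega(q_\infty)$ is the identity component of $\On(q_\infty)$. Suppose $q\in\cS(\Q)$ and $g\in\SL_n(\R)$ are such that $\tp gqg$ is a multiple of $q_\infty$. Then $\Gamma gH_0$ is a closed orbit with finite invariant measure, and we call it a \emph{rational orbit}. It is compact if $q$ is anisotropic over $\Q$. Let $\cN(\pi_\infty)$ be the common kernel of the $H_0$-invariant linear forms on $\pi_\infty$.

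\begin{proposition}\label{prop:orbits}
A function $\phi\in\cC$ has integral zero over every rational orbit if and only if $\phi_\pi\in\cN(\pi_\infty)\otimes\pi_f^{K_f}$ for every spinorial $\pi$. If $n\le4$, the same is true with only the compact rational orbits.
\end{proposition}

\begin{proof}
Integration over a rational orbit is a continuous $H_0$-invariant form on $\cC$, so it annihilates $\cN(\pi_\infty)\otimes\pi_f^{K_f}$. Since $q$ is indefinite, $\Spin(q)$ satisfies strong approximation \cite[Theorem 7.12]{PR}. The integral over the orbit is therefore a constant multiple of $\int_{[\Spin(q)]}\phi(hg)\,dh$. The latter extends to a form on all of $\pi$ that is invariant under each group $\Omega(q)$ over $\Q_p$. So it vanishes on $\pi$ unless $\pi$ is spinorial. This proves that the condition is sufficient.

Conversely, suppose that the integrals of $\phi$ over the rational orbits vanish. Consider the linear forms
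\begin{equation}\label{eq:forms}
\phi\mapsto\int_{[\On(q)]}\phi(hg)\,\varepsilon(h)\,dh,
\end{equation}
where $q\in\cS(\Q)$, where $\varepsilon$ is an automorphic character with $\varepsilon^2=1$, and where $g\in G(\A)$ satisfies $\tp g_\infty qg_\infty=q_\infty$. For any compact open subgroup $K'$ of the finite adelic points of $\On(q)$, the space $[\On(q)]/K'$ is a finite union of orbits of $\On(q)(\R)^\circ$. So each form (\ref{eq:forms}) is a finite linear combination of integrals over rational orbits, attached to forms equivalent to $q$. Hence $\phi$ lies in the common kernel of the forms (\ref{eq:forms}).

This kernel is closed in $\cC$. It is stable under the Hecke algebra of $K_f$, because the finite part of $g$ is arbitrary. The unramified Hecke operators form a $*$-algebra that separates the cuspidal representations, by strong multiplicity one. So the projection onto $\pi$ is a strong limit of Hecke operators. These operators commute with differentiation, and it follows that $\phi_\pi$ lies in the kernel.

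Write $\phi_\pi=\sum\xi_i\otimes\eta_i$, where the $\eta_i$ form a basis of $\pi_f^{K_f}$. The Hecke algebra acts irreducibly on this space, so each $\xi_i\otimes\eta_i$ lies in the kernel. Translating by the finite adelic group, we see that the forms (\ref{eq:forms}) vanish on $\xi_i\otimes\pi_f$. If $\pi$ is spinorial, Corollary \ref{cor:spin} forces $\xi_i\in\cN(\pi_\infty)$.

If $n\le4$, we repeat the argument using only anisotropic $q$. In the last step, add to $S$ a prime $p$ at which $\pi$ is unramified, and take $q_p$ anisotropic. This is permissible because $\pi_p$ has a nonzero $\On(q_p)$-invariant form, by Theorem \ref{thm:local} with $\chi_p=1$.
\end{proof}

\subsection{Cohomological vectors}

In this subsection, $(n_+,n_-)=(\lceil n/2\rceil,\lfloor n/2\rfloor)$, so that $d=n_+n_-$. Let $K=\SOn(n)$, let $\g=\mathfrak k\oplus\p$ be the complexified Cartan decomposition of $\SL_n(\R)$, and let $\h$ be the complexified Lie algebra of $H_0$. Fix a nonzero real vector $\zeta\in\bigwedge^d(\h\cap\p)$.

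We recall three known results. First, $H^d_{\rm cusp}(\Gamma,\C)$ is the space of harmonic cuspidal $d$-forms, and
\begin{equation}\label{eq:coh}
H^d_{\rm cusp}(\Gamma,\C)=\bigoplus_\pi\Hom_K({\textstyle\bigwedge^d}\p,\pi_\infty)\otimes\pi_f^{K_f}.
\end{equation}
The sum is finite, and each $\pi_\infty$ that occurs restricts to $\SL_n(\R)$ as a sum of one or two modules $A_\gb$. Here $\gb$ is a Borel subalgebra stable under the Cartan involution, and its nilradical $\gu$ satisfies $\dim(\gu\cap\p)=d$. (See \cite{BW} and \cite[\S3.5]{Cl}.)

Second, the only $K$-type common to $A_\gb$ and $\bigwedge^d\p$ is the lowest $K$-type of $A_\gb$. It occurs once in $\bigwedge^d\p$, where it is generated by the line $\bigwedge^d(\gu\cap\p)$ \cite[\S3]{VZ}.

Third, if $\xi\ne0$ lies in the lowest $K$-type of an irreducible unitary representation of $\SL_n(\R)$ with nonzero cohomology, then $\langle\exp(x)\xi,\xi\rangle>0$ for all real $x\in\p$. This is a case of Sun's theorem \cite{Su2}.

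\begin{lemma}\label{lem:arch}
If $\pi$ occurs in (\ref{eq:coh}) and $\omega\in\Hom_K(\bigwedge^d\p,\pi_\infty)$ is nonzero, then $\omega(\zeta)\notin\cN(\pi_\infty)$.
\end{lemma}

\begin{proof}
Consider the basis of $\C^n$ made up of the vectors $e_j\pm ie_{n_++j}$ for $1\le j\le n_-$, together with $e_{n_+}$ when $n$ is odd. The matrices that are diagonal in this basis form a fundamental Cartan subalgebra. After conjugating by $K$, we may assume that $\gb$ contains it. The basis is orthogonal for $q_\infty$, and a triangular skew-adjoint matrix is zero. So $\gb\cap\h=0$, and $\gb+\h=\g$ by a count of dimensions.

Taking orthogonal complements for the trace form gives $\gu\cap\h^\perp=0$. Hence the trace form pairs $\gu\cap\p$ perfectly with $\h\cap\p$. As $\zeta$ is real, it is not orthogonal to the line $\bigwedge^d(\gu\cap\p)$. It follows that every nonzero element of $\Hom_K(\bigwedge^d\p,A_\gb)$ sends $\zeta$ to a nonzero vector in the lowest $K$-type.

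Thus $\xi=\omega(\zeta)$ is nonzero, and its components in the orthogonal summands $A_\gb$ lie in the lowest $K$-types. It is fixed by the connected group $K\cap H_0$. The Cartan decomposition of $H_0$ and Sun's theorem show that $\langle\pi_\infty(h)\xi,\xi\rangle>0$ for all $h\in H_0$. By Lemma \ref{lem:conv}, $\xi'\mapsto\int_{H_0}\langle\pi_\infty(h)\xi',\xi\rangle\,dh$ is an $H_0$-invariant linear form. It is positive at $\xi$.
\end{proof}

\subsection{Main results}\label{sec:main}

For the signature of the previous subsection, each rational orbit gives an \emph{orthogonal cycle}
$$C=(\Gamma\cap gH_0g^{-1})\bs gH_0/(K\cap H_0)\longrightarrow\Gamma\bs X,$$
which is oriented by $\zeta$. The integral of $\omega\in H^d_{\rm cusp}(\Gamma,\C)$ over $C$ is a positive multiple of the integral of the function $\omega(\zeta)\in\cC$ over the orbit. The \emph{cuspidal projection} of $C$ is the harmonic cuspidal form $\eta_C$ of complementary degree such that $\int_C\omega=\int_{\Gamma\bs X}\omega\wedge\eta_C$ for all such $\omega$.

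\begin{theorem}\label{maintheorem}
Let $n\ge3$ and $d=\lfloor n^2/4\rfloor$, and let $\Gamma$ be as above.
\begin{enumerate}
\item A class in $H^d_{\rm cusp}(\Gamma,\C)$ has integral zero over every orthogonal cycle if and only if its component at every spinorial $\pi$ is zero.
\item If $\Gamma$ has Iwahori level, every nonzero class in $H^d_{\rm cusp}(\Gamma,\C)$ has a nonzero integral over some orthogonal cycle. Equivalently, the forms $\eta_C$ span $H^{\dim X-d}_{\rm cusp}(\Gamma,\C)$.
\item Suppose $\Gamma$ has Iwahori level, and let $(n_+,n_-)$ be any indefinite signature. A function in $\cC$ has integral zero over every rational orbit of $H_0$ if and only if it lies in the closed span of the coboundaries $x\mapsto\phi(xh)-\phi(x)$, with $\phi\in\cC$ and $h\in H_0$.
\end{enumerate}
If $n$ is $3$ or $4$, these statements remain true when only compact cycles and orbits are used.
\end{theorem}

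\begin{proof}
Write the component at $\pi$ of a class $\omega$ as $\sum\omega_i\otimes\eta_i$, where the $\eta_i$ form a basis of $\pi_f^{K_f}$. The component of the function $\omega(\zeta)$ is then $\sum\omega_i(\zeta)\otimes\eta_i$. By Lemma \ref{lem:arch}, this lies in $\cN(\pi_\infty)\otimes\pi_f^{K_f}$ only when every $\omega_i$ is zero. So (1) follows from Proposition \ref{prop:orbits}.

Statement (2) follows from (1) and Lemma \ref{lem:iwahori}. Its two forms are equivalent because the Hodge star shows that the wedge pairing on harmonic cuspidal forms is perfect.

In (3), limits of coboundaries clearly have vanishing integrals. Conversely, suppose the integrals of $\phi$ vanish. By Proposition \ref{prop:orbits} and Lemma \ref{lem:iwahori}, each $\phi_\pi$ is annihilated by all continuous $H_0$-invariant forms on $\cC$. Hence so is $\phi$, and the Hahn--Banach theorem applies.

The last assertion follows from the last assertion of Proposition \ref{prop:orbits}.
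\end{proof}

We close by explaining why the twist by the spinor norm is needed. Suppose $n$ is odd and $\pi$ occurs in (\ref{eq:coh}). Then $\pi_\infty$ is induced from a character and the discrete series representations of $\GL_2(\R)$ of weights $3,5,\dots,n$ \cite{Cl}. The element $-1$ lies in every binary orthogonal group, and it acts by $-1$ in these discrete series. Applying Theorem \ref{thm:local} with $\chi=1$ to $\pi_\infty$ and $\pi_\infty\otimes{\rm sgn}$, we see that $\pi_\infty$ has no nonzero $\SOn(q)(\R)$-invariant form for any $q$. So all untwisted orthogonal periods vanish on $\pi$.

\appendix
\section{Three Estimates}

In the first two lemmas, $F$ is local and the notation is that of \S\ref{sec:double}. The number $e<\half$ is attached to $\pi$ as in (\ref{eq:nt}).

\begin{lemma}\label{lem:A1}
The operator $\cM(s)$ is holomorphic for $\re s>e$. For such $s$ and $f\in I(s)$,
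$$\beta\big(\cM(s)f(g)\big)=\int_U\beta(f(wug))\,du,$$
and the integral of the absolute value is bounded for $g$ in a compact set.
\end{lemma}

\begin{proof}
Let $K^\square$ be the standard maximal compact subgroup of $\GG$. By (\ref{eq:bound}), we have $|\beta(f(g))|\le p(f)\Psi(g)$, where $p$ is a continuous seminorm and
$$\Psi(u\,\diag(a,b)\,k)=|\det a/\det b|^{\re s+n/2}\;\Xi(\tp b\,a)\,\nu(a)^e\nu(b)^e$$
for $u\in U$ and $k\in K^\square$. Conjugation by $K^\square\cap M$ preserves $du$. So $\int_U\Psi(wu)\,du$ is unchanged if $\Psi$ is averaged on the left over this group. By (\ref{eq:xi}), this replaces $\Xi(\tp ba)$ by $\Xi(a)\Xi(b)$. For the element $wu$, the Cartan coordinates of $a$ have absolute value at most $1$ and those of $b$ at least $1$. Hence $\nu(a)\nu(b)=|\det b/\det a|$, and we are left with
$$\int_U|\det a/\det b|^{\re s-e+n/2}\,\Xi(a)\,\Xi(b)\,du .$$
This is the usual majorant of the intertwining integral of a tempered representation, and it converges for $\re s>e$ \cite{Wp}, \cite{Wa}. It also majorizes the pairing of $\cM(s)f(1)$ with any vector in the contragredient of $\pi\otimes\pi'$. This gives the holomorphy.

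For $g=1$, both sides of the asserted identity are continuous in $f$. They agree if $f$ is smoothed on the right by a test function on $M$, since this has the effect of replacing $\beta$ by a vector in the contragredient. Now let the test function run through an approximate identity. The case of general $g$ follows by translation.
\end{proof}

\begin{lemma}\label{lem:A2}
Given $f\in I(0)$, there is an entire function $b(s)$ with $b(\half)\ne0$ such that both $b(s)$ and $b(s)\cM(s)f_s$ are entire and of at most exponential growth in vertical strips. (Sections are compared by restriction to $K^\square$.)
\end{lemma}

\begin{proof}
If $F$ is nonarchimedean with residue field of order $\mathsf q$, then $\cM(s)f_s$ is a rational function of $\mathsf q^{-s}$ \cite[IV.1.1]{Wp}. It is regular at $\half$ by Lemma \ref{lem:A1}, and we take $b$ to be its reduced denominator.

Let $F$ be archimedean. Vogan and Wallach \cite{VW} (see also \cite[\S10.1]{Wa}) prove a difference equation $b_0(s)\cM(s)=\cM(s+k)D(s)$ on smooth sections. Here $k>0$, $b_0$ is a nonzero polynomial, and $D(s)$ is a continuous operator that depends polynomially on $s$. Let $r_1,\dots,r_l$ be the roots of $b_0$ and put $B(s)=\prod\Gamma((s-r_j)/k)^{-1}$. Then $B(s)\cM(s)$ is a constant multiple of $B(s+k)\cM(s+k)D(s)$. Far to the right, $\cM(s)$ is given by an absolutely convergent integral and is bounded in vertical strips. By iteration, $B(s)\cM(s)f_s$ is entire and has the required growth. Since $\cM(s)$ is holomorphic at $\half$, we may divide $B$ by a power of $s-\half$ to obtain $b$.
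\end{proof}

\begin{lemma}\label{lem:A3}
Let $F$ be a number field. For large $N$, the series $\sum\|\gamma g\|_P^{-N}$, taken over $\gamma\in P(F)\bs\GG(F)$, is bounded on $\GG(\A)$ and converges locally uniformly.
\end{lemma}

\begin{proof}
We may assume that $|\det g|=1$, and we use the standard properties of heights \cite[I.2.2]{MW}. Since $[U]$ is compact, $\inf_{\delta\in P(F)}\|\delta g\|\ll\|g\|_P^{N_0}$ for some $N_0$. So the series is dominated by $\sum_{\gamma\in\GG(F)}\|\gamma g\|^{-N/N_0}$, which converges locally uniformly for large $N$. This sum is left $\GG(F)$-invariant, so we may assume that $\|g\|\le2\|\gamma g\|$ for all $\gamma$. Then $\|\gamma\|\ll\|\gamma g\|\,\|g\|\ll\|\gamma g\|^2$. The sum is thus dominated by $\sum_\gamma\|\gamma\|^{-N/2N_0}$, which is finite for large $N$.
\end{proof}

\begin{thebibliography}{MW2}

\bibitem[AB]{AB} A. Ash and A. Borel, \emph{Generalized modular symbols}, Lecture Notes in Math. 1447, Springer, 1990, 57--75.

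\bibitem[AGG]{AGG} A. Ash, D. Grayson and P. Green, \emph{Computations of cuspidal cohomology of congruence subgroups of $\SL(3,\Z)$}, J. Number Theory 19 (1984).

\bibitem[AGR]{AGR} A. Ash, D. Ginzburg and S. Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. 296 (1993).

\bibitem[BO]{BO} Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric spaces}, Int. Math. Res. Not. (2007).

\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. M{\oe}glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BCG]{BCG} G. Boxer, F. Calegari and T. Gee, \emph{Cuspidal cohomology classes for $\GL_n(\Z)$}, arXiv:2309.15944.

\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

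\bibitem[Do]{Do} V. C. Do, \emph{Le lemme fondamental m\'etaplectique de Jacquet et Mao en \'egales caract\'eristiques}, arXiv:1207.3007.

\bibitem[GS]{GS} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001).

\bibitem[GO]{GO} M. Gurevich and O. Offen, \emph{A criterion for integrability of matrix coefficients with respect to a symmetric space}, J. Funct. Anal. 270 (2016).

\bibitem[HL]{HL} J. Hakim and J. Lansky, \emph{Distinguished tame supercuspidal representations and odd orthogonal periods}, Represent. Theory 16 (2012).

\bibitem[Ja]{Ja} H. Jacquet, \emph{Repr\'esentations distingu\'ees pour le groupe orthogonal}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[JLR]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

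\bibitem[K]{K} S. Katok, \emph{Closed geodesics, periods and arithmetic of modular forms}, Invent. Math. 80 (1985).

\bibitem[LR]{LR} E. Lapid and J. Rogawski, \emph{Periods of Eisenstein series: the Galois case}, Duke Math. J. 120 (2003).

\bibitem[LS]{LS} R. Lee and J. Schwermer, \emph{Geometry and arithmetic cycles attached to $\SL_3(\Z)$, I}, Topology 25 (1986).

\bibitem[Li]{Li} A. N. Liv\v sic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972).

\bibitem[Ma]{Ma} Z. Mao, \emph{A fundamental lemma for metaplectic correspondence}, J. Reine Angew. Math. 496 (1998).

\bibitem[MOY]{MOY} N. Matringe, O. Offen and C. Yang, \emph{Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations}, arXiv:2509.00441.

\bibitem[MR]{MR} J. Millson and M. S. Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).

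\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[MW2]{MW2} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MP]{MP} A. Moy and G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Sh]{Sh} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[Su1]{Su1} B. Sun, \emph{Bounding matrix coefficients for smooth vectors of tempered representations}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[Su2]{Su2} B. Sun, \emph{Positivity of matrix coefficients of representations with real infinitesimal characters}, Israel J. Math. 170 (2009).

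\bibitem[SZ]{SZ} B. Sun and C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).

\bibitem[VW]{VW} D. Vogan and N. Wallach, \emph{Intertwining operators for real reductive groups}, Adv. Math. 82 (1990).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. 53 (1984).

\bibitem[Wp]{Wp} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups I, II}, Academic Press, 1988 and 1992.

\bibitem[War]{War} G. Warner, \emph{Harmonic analysis on semi-simple Lie groups I}, Springer, 1972.

\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[Zh]{Zh} C. Zhang, \emph{Local periods for discrete series representations}, J. Funct. Anal. 271 (2016).

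\bibitem[Zo]{Zo} J. Zou, \emph{Supercuspidal representations of $\GL_n(F)$ distinguished by an orthogonal involution}, arXiv:2011.07349.

\end{thebibliography}

\end{document}
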